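\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Scattering by square integrable potentials]{Scattering by square integrable potentials with angular regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Simon's $L^2$ conjecture, in every dimension, for potentials that are square integrable in the radius with values in Lipschitz functions of the angle, by constructing modified wave operators as mean square limits in time. We also prove that these operators need not exist as strong limits, which answers the question left open by Christ and Kiselev for $L^2$ potentials on the line.
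\end{abstract}

\maketitle

\section{Introduction}

We prove here that a potential on $\RR^n$ which is square integrable in the radial variable, and has one angular derivative of the same size, reflects outgoing waves too weakly to stop them. Informally, every free wave, with its phase corrected by the integral of $V$ along rays, describes a solution of the Schr\"odinger equation for $H=-\Delta+V$ at all large times outside a set of density zero. No radial regularity is required. As a consequence, the absolutely continuous spectrum of $H$ covers $[0,\infty)$, with infinite multiplicity if $n\geq2$. We also prove that the exceptional times can occur, even for $n=1$.

For $n=1$ and $V\in L^2$, Deift and Killip \cite{DK} showed that the absolutely continuous spectrum fills $[0,\infty)$. Christ and Kiselev \cite{CK} constructed the modified wave operators for $V\in L^p$, $p<2$. Their existence for $p=2$ is recorded as an open problem in \cite[Sections 2 and 4]{DenKis}, and Muscalu, Tao and Thiele \cite{MTT} showed that the multiple scattering series used in \cite{CK} can diverge at this exponent. For Dirac operators, whose free evolution has no dispersion, the answer is positive by a theorem of Denisov \cite{DenDirac}. For Jacobi matrices, Denisov and Young \cite{DY} obtained wave operators under the Szeg\H{o} condition and a mild additional assumption.

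For $n\geq2$, Simon \cite{Simon} conjectured that
\begin{equation}\label{eq:Simon}
\int V(x)^2(1+|x|)^{1-n}\,dx<\infty
\end{equation}
implies absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$. Becker and Yang \cite{BY} recently disproved this, so some structure has to be assumed. The closest positive result to ours is due to Perelman \cite{Per}: the absolutely continuous spectrum fills $[0,\infty)$ if $V$ and its first angular derivatives are $O(|x|^{-1/2-\ep})$. Denisov \cite{Den04,Den19} treated oscillating potentials $V=\dv Q$ in $\RR^3$. In another direction, Safronov \cite{Saf} imposed an integral condition on the gradient of the radial primitive of $V$, and obtained absolutely continuous spectrum for almost every coupling constant. Our hypothesis is a version of his that is uniform on each sphere, and no coupling constants are excluded.

We now fix notation. Let $n\geq1$ and write $x=r\omega$, $\omega\in\Sph$, where $\mathbb S^0=\{\pm1\}$. We consider potentials
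\begin{equation}\label{eq:hyp}
V=\pa_rW+\dv Q+V_s,\qquad |\nabla W|^2+|Q|^2+|V_s|\leq\eta(r)^2,\quad 0\leq\eta\in L^2(0,\infty).
\end{equation}
Here $W,Q,V_s$ are real, $W\in H^1_{\rm loc}$ is continuous with $W(0)=0$, and the divergence is distributional. The operator $H$ is defined by its quadratic form on $H^1(\RR^n)$. Dollard's modified free evolution \cite{Dollard} is the Fourier multiplier
\begin{equation}\label{eq:Dollard}
\widehat{U(t)f}(\xi)=e^{-it|\xi|^2-i\vartheta_t(\xi)}\hat f(\xi),\qquad \vartheta_t(\xi)=\frac{W(2t\xi)}{2|\xi|},\quad t>0.
\end{equation}
Negative times are obtained by complex conjugation.

If $n=1$, every $V\in L^1+L^2$ satisfies \eqref{eq:hyp}. For $V\in L^2$ one takes $W(r\omega)=\int_0^rV(\rho\omega)\,d\rho$, and \eqref{eq:Dollard} is then the evolution in the problem just mentioned. For $n\geq2$ the main example is a potential which is bounded on the unit ball and satisfies
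\begin{equation}\label{eq:Holder}
\int_1^\infty r^{1-\alpha}\,\|V(r\,\cdot)\|^2_{C^{0,\alpha}(\Sph)}\,dr<\infty
\end{equation}
for some $\alpha\in[0,1]$, with $C^{0,0}=L^\infty$; see Lemma~\ref{lemma:decomp}. The case $\alpha=1$ contains Perelman's class and the radial potentials that are square integrable in $r$ at infinity.

\begin{thm}\label{thm:mean}
Suppose that \eqref{eq:hyp} holds. There is an isometry $\Omega$ of $L^2(\RR^n)$ into itself such that $e^{-isH}\Omega=\Omega e^{is\Delta}$ for $s\in\RR$, and
\begin{equation}\label{eq:mean}
\lim_{T\to\infty}\frac1T\int_0^T\|e^{itH}U(t)f-\Omega f\|^2\,dt=0,\qquad f\in L^2(\RR^n).
\end{equation}
If $n=1$ and $V\in L^1+L^2$, the range of $\Omega$ is the absolutely continuous subspace of $H$.
\end{thm}

Thus a part of $H$ is unitarily equivalent to $-\Delta$. With the Sobolev embedding on $\Sph$ this gives the following.

\begin{cor}\label{cor:Simon}
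Let $n\geq2$ and let $V$ be real and bounded on the unit ball. If \eqref{eq:Holder} holds, then $H$ has absolutely continuous spectrum of infinite multiplicity almost everywhere on $[0,\infty)$. In particular this is so if $V$ and its derivatives along rotation vector fields, up to some order $m>(n+1)/2$, satisfy \eqref{eq:Simon}.
\end{cor}

\begin{rem}
The condition $\eta\in L^2$ cannot be relaxed to $\eta=O(r^{-1/2})$, as the one-dimensional examples in \cite{KLS} show. We do not claim completeness of $\Omega$ for $n\geq2$.
\end{rem}

The average in \eqref{eq:mean} can be removed at the price of logarithms, and some such price has to be paid.

\begin{thm}\label{thm:strong}
Suppose that \eqref{eq:hyp} holds and that $(\log R)^2\int_R^{2R}\eta^2\,dr\to0$ as $R\to\infty$. Then $e^{itH}U(t)\to\Omega$ strongly as $t\to\infty$.
\end{thm}

\begin{thm}\label{thm:counter}
For every $n\geq1$ there is a smooth real radial potential, vanishing for $r\leq2$, with
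$$
\int_0^\infty V(r)^2\,dr<\infty,\qquad |V(r)|\leq C(r\log r)^{-1/2}\quad(r\geq2),
$$
such that, for $W=\int_0^rV$, the norm limit of $e^{itH}U(t)f$ as $t\to\infty$ exists only if $f=0$.
\end{thm}

This potential satisfies $\log R\int_R^{2R}V^2\,dr=O(1)$. Hence the best power of the logarithm in Theorem~\ref{thm:strong} lies between $1$ and $2$. We do not determine it.

Our approach is loosely inspired by de Hoop, Uhlmann and Vasy \cite{HUV}. They consider wave equations whose coefficients are rough across a submanifold and regular along it. A positive commutator estimate, with errors controlled by a weaker background bound, shows that the reflected wave is smoother than the incident one, and no series of reflections has to be summed. Here the role of the submanifold is played by all the spheres $|x|=r$ at once, and the role of smoothness by decay at infinity. Once the phase of the transmitted wave is factored out, the amplitude is merely bounded in $r$, while its gradient, which carries the reflected wave, is square integrable.

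Our commutant is an exponential weight, as in Combes and Thomas \cite{CT} and Agmon \cite{Agmon}. The use of analyticity in the energy goes back to \cite{DK,Killip}, and in higher dimensions to \cite{Den04} and, with a WKB factor, to \cite{Per}. The main new point is that, for the weight given by the travel time, the estimate closes with $\eta\in L^2$ and loses only one power of the distance to the real axis.

In Section~\ref{sec:structure} we derive the commutator identity, and in Section~\ref{sec:phase} we discuss the phase and the modified free waves. Section~\ref{sec:reflection} contains the main estimate, which is brought to real energies in Section~\ref{sec:average}. Theorems~\ref{thm:mean}, \ref{thm:strong} and \ref{thm:counter} are proved in Sections~\ref{sec:wave}, \ref{sec:strong} and \ref{sec:counter}, respectively.

\section{The structure of the commutator estimate}\label{sec:structure}

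We write $\|u\|$ for the norm in $L^2(\RR^n)$, and $\|u\|_r$ for the $L^2$ norm on the sphere $|x|=r$ with its surface measure. Let $A_\rho=\{\rho<|x|<\rho+1\}$. The surface measure is nondecreasing in $r$, so for $u\in H^1$,
$$
\frac{d}{dr}\|u\|_r^2\geq-2\int_{|x|=r}|u|\,\big|\nabla|u|\big|.
$$
Integration gives, for all $\rho>0$,
\begin{equation}\label{eq:trace}
\|u\|_\rho^2\leq2\|u\|\,\|\nabla u\|,\qquad \|u\|_\rho^2\leq2\|u\|^2_{L^2(A_\rho)}+\big\|\nabla|u|\big\|^2.
\end{equation}
We also have
\begin{equation}\label{eq:eta}
\|\eta u\|\leq\|\eta\|_{L^2(0,\infty)}\sup_r\|u\|_r.
\end{equation}
Consequently the potential terms in
$$
q(u,\varphi)=\int\nabla u\cdot\nabla\bar\varphi+(\pa_rW+V_s)u\bar\varphi-Q\cdot\nabla(u\bar\varphi)
$$
are infinitesimally form bounded with respect to $-\Delta$. So $q$ defines a self-adjoint operator $H$ with form domain $H^1$. The group $e^{itH}$ is uniformly bounded on $H^{\pm1}$, and for $z$ in a bounded set
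\begin{equation}\label{eq:background}
\|(H-z)^{-1}\|_{H^{-1}\to H^1}\leq C|\im z|^{-1}.
\end{equation}
This will be our background estimate. By \eqref{eq:trace} and \eqref{eq:eta}, a bounded function whose gradient is $O(1+\eta)$ is a bounded multiplier on $H^{\pm1}$.

\begin{lemma}\label{lemma:identity}
Let $y=\im k>0$, and let $S$ be real and bounded with $\nabla S=O(1+\eta)$. For $u\in H^1$ put
$$
v=e^{yS}u,\qquad d=e^{yS}(\nabla u-iku\nabla S)=\nabla v-i(\re k)v\nabla S.
$$
Then $|\nabla|v||\leq|d|$, and
\begin{equation}\label{eq:identity}
\begin{aligned}
&\|d\|^2+\int\big(\pa_rW+V_s+|k|^2(1-|\nabla S|^2)\big)|v|^2-\int Q\cdot\nabla|v|^2\\
&\qquad=-y^{-1}\im\big(\bar k\,\langle(H-k^2)u,e^{2yS}u\rangle\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The inequality follows from $\re(\bar vd)=\re(\bar v\nabla v)$. With $j=\im(\bar v\nabla v)$, the pairing on the right of \eqref{eq:identity} equals
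$$
\int|\nabla v|^2+2iy\nabla S\cdot j+(\pa_rW+V_s-k^2-y^2|\nabla S|^2)|v|^2-Q\cdot\nabla|v|^2.
$$
The real linear map $z\mapsto-y^{-1}\im(\bar kz)$ fixes real numbers, sends $2iy$ to $-2\re k$, and sends $-k^2$ to $|k|^2$. It remains to use
$$
|d|^2=|\nabla v|^2-2(\re k)\nabla S\cdot j+(\re k)^2|\nabla S|^2|v|^2.\qedhere
$$
\end{proof}

Errors of size $\eta^2|v|^2$ or $\eta|v||d|$ in \eqref{eq:identity} are acceptable. The term $\pa_rW|v|^2$ is larger, and has to be cancelled by the choice of $S$. Only first derivatives of $S$ occur, so this can be done without differentiating $V$ in $r$.

\section{Phase functions and modified free waves}\label{sec:phase}

We first check that the main example fits into our framework.

\begin{lemma}\label{lemma:decomp}
If $V$ is real, bounded on the unit ball, and satisfies \eqref{eq:Holder}, then it satisfies \eqref{eq:hyp}.
\end{lemma}

\begin{proof}
Put $V_s=V$ and $W=Q=0$ for $r<1$. For $r\geq1$, with $\Delta_\omega$ the Laplacian on $\Sph$, put $V_s=0$ and
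$$
W(r\,\cdot)=\int_1^re^{\Delta_\omega/\rho}V(\rho\,\cdot)\,d\rho,\qquad Q(r\,\cdot)=-r\int_0^{1/r}\nabla_\omega e^{s\Delta_\omega}V(r\,\cdot)\,ds.
$$
The field $Q$ is tangent to the spheres, so $\dv Q=(1-e^{\Delta_\omega/r})V$ for $r\geq1$, and the decomposition holds. Let $\gamma(r)=1_{r\geq1}r^{(1-\alpha)/2}\|V(r\,\cdot)\|_{C^{0,\alpha}}$, so $\gamma\in L^2$. The standard bound $\|\nabla_\omega e^{s\Delta_\omega}\varphi\|_\infty\leq Cs^{(\alpha-1)/2}\|\varphi\|_{C^{0,\alpha}}$, $0<s\leq1$, gives
$$
|Q|+|\nabla W|\leq C\Big(\gamma(r)+\frac1r\int_0^r\gamma\Big).
$$
The right side is in $L^2$ by Hardy's inequality.
\end{proof}

From now on \eqref{eq:hyp} is assumed. We have $|W|\leq\int_0^r\eta$, so
\begin{equation}\label{eq:W}
|W(x)|\leq C\sqrt r,\qquad W(x)=o(\sqrt r)\ \text{uniformly as}\ r\to\infty.
\end{equation}
The phase of the transmitted wave and the associated travel time are
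$$
\Phi_k=kr-\frac W{2k},\qquad S_k=r+\frac W{2|k|^2}.
$$
They satisfy
\begin{equation}\label{eq:eikonal}
\im\Phi_k=(\im k)S_k,\qquad \nabla\Phi_k\cdot\nabla\Phi_k+\pa_rW-k^2=\frac{|\nabla W|^2}{4k^2},
\end{equation}
and $S_k\geq r/2-C$ when $|k|$ is bounded below.

Following Yafaev \cite{Yafaev}, we replace $U(t)$ by the unitary operator
$$
\tilde U(t)f(x)=(2it)^{-n/2}e^{ir^2/4t-itW(x)/r}\hat f(x/2t),
$$
where the Fourier transform is normalized to be unitary.

\begin{lemma}\label{lemma:free}
For $f\in L^2$ and $s\in\RR$, both $U(t)f-\tilde U(t)f$ and $U(t+s)f-U(t)e^{is\Delta}f$ tend to zero as $t\to\infty$.
\end{lemma}

\begin{proof}
For $\xi\neq0$, the difference $\vartheta_{t+s}(\xi)-\vartheta_t(\xi)$ is bounded by a multiple of the integral of $\eta$ over an interval of fixed length that recedes to infinity. It therefore tends to zero, which gives the second statement.

For the first we may take $\hat f\in C_c^\infty(\RR^n\setminus0)$. Let $\hat\varphi_t=e^{-i\vartheta_t}\hat f$. The formula for the free kernel shows that
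$$
\|U(t)f-\tilde U(t)f\|=\|(e^{ir^2/4t}-1)\varphi_t\|\leq t^{-1/2}\|r\varphi_t\|=t^{-1/2}\|\nabla\hat\varphi_t\|.
$$
On $\supp\hat f$ we have $|\nabla\vartheta_t|\leq C(t\eta(2t|\xi|)+|W(2t\xi)|)$. By a change of variables and \eqref{eq:W}, this has $L^2$ norm $o(\sqrt t)$.
\end{proof}

We need stationary phase for amplitudes that vary almost as fast as the stationary phase scale allows.

\begin{lemma}\label{lemma:Fresnel}
Let $t>0$, and let $A\in C_c^\infty(\RR)$ satisfy $|A|\leq C_0$ and $t^{-1/2}|A'|+t^{-1}|A''|\leq\ep\leq1$. Then, with a constant depending only on $C_0$,
$$
\int e^{i\kappa r-i\kappa^2t}A(\kappa)\,d\kappa=\sqrt{\pi/it}\;e^{ir^2/4t}\big(A(r/2t)+O(\ep^{1/3})\big).
$$
\end{lemma}

\begin{proof}
We must evaluate $\int e^{-is^2}B(s)\,ds$, where $B(s)=A(r/2t+s/\sqrt t)$. By two integrations by parts, inserting a smooth cutoff to $|s|\leq M$ costs $O(M^{-1})$. Replacing $B$ by $B(0)$ then costs $O(\ep M^2)$, and removing the cutoff from the Fresnel integral costs $O(M^{-1})$. Take $M=\ep^{-1/3}$.
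\end{proof}

\section{Reflection estimate}\label{sec:reflection}

Let $\cX$ be the space of $w\in H^1_{\rm loc}$, and $\cY$ the space of pairs $\ell=(G,g)$ of a vector field and a function, with finite norms
$$
\|w\|_\cX=\|\nabla w\|+\sup_r\|w\|_r,\qquad \|\ell\|_\cY=\|G\|+\int_0^\infty\|g\|_r\,dr.
$$
A pair represents the distribution $g-\dv G$, that is, the functional
$$
\ell(z)=\int G\cdot\nabla\bar z+g\bar z,\qquad|\ell(z)|\leq\|\ell\|_\cY\|z\|_\cX.
$$
We denote by $E_k\ell$ the product of this distribution with $e^{i\Phi_k}$, so that $\langle E_k\ell,\varphi\rangle=\ell(e^{-i\Phi_{\bar k}}\varphi)$.

Let $K$ be a compact subset of $\{\re k>0,\ \im k\geq0\}$. For $k\in K$ the function $e^{-i\Phi_{\bar k}}$ is uniformly bounded, with gradient $O(1+\eta)$. Hence
\begin{equation}\label{eq:E}
\|E_k\ell\|_{H^{-1}}\leq C\|\ell\|_\cY.
\end{equation}

\begin{prop}\label{prop:reflection}
There is $C$ such that, for $k\in K$ with $y=\im k>0$ and all compactly supported $\ell\in\cY$, the function
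$$
w=e^{-i\Phi_k}(H-k^2)^{-1}E_k\ell
$$
satisfies $\|w\|_\cX\leq Cy^{-1}\|\ell\|_\cY$.
\end{prop}

\begin{proof}
Let $\|\ell\|_\cY=1$ and $u=e^{i\Phi_k}w$. By \eqref{eq:background} and \eqref{eq:E}, $\|u\|_{H^1}\leq C/y$. Take $L$ so large that $S_k<L$ on $\supp\ell$, and set
$$
S^L=\min(S_k,L),\qquad v_L=e^{yS^L}u,\qquad d_L=e^{yS^L}(\nabla u-iku\nabla S^L).
$$
The quantity
$$
N=\|d_L\|+\sup_r\|v_L\|_r
$$
is finite, since $v_L\in H^1$. As $\nabla\Phi_k-k\nabla S_k=O(\eta)$,
\begin{equation}\label{eq:wv}
|w|=|v_L|,\qquad|\nabla w|\leq|d_L|+C\eta|v_L|\qquad\text{on}\ \{S_k<L\}.
\end{equation}
By \eqref{eq:eta} it therefore suffices to prove that $N\leq C/y$ uniformly in $L$.

Given $\rho>0$, define $h(r)$ by $h(0)=0$ and $h'=\frac121_{(\rho,\rho+1)}$. We apply Lemma~\ref{lemma:identity} with $S=S^L-h$. Where $S_k<L$ we have $\nabla S=(1-h')\omega+\nabla W/(2|k|^2)$, so
$$
\pa_rW+|k|^2(1-|\nabla S|^2)=|k|^2(2h'-h'^2)+h'\pa_rW-\frac{|\nabla W|^2}{4|k|^2}.
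$$
Almost everywhere on $\{S_k\geq L\}$ the left side equals $\pa_rW+|k|^2(1-h'^2)$. In both regions it is at least $\frac12|k|^21_{A_\rho}-C\eta^2$. Moreover,
$$
\big|Q\cdot\nabla|v|^2\big|\leq\tfrac12|d|^2+2\eta^2|v|^2.
$$
Since $e^{-i\Phi_{\bar k}+2yS_k}=e^{-i\Phi_k}$, the pairing in \eqref{eq:identity} equals $\ell(e^{-2yh}w)$, which is $O(N)$ by \eqref{eq:wv} and \eqref{eq:eta}. We obtain
$$
\|d\|^2+\|v\|^2_{L^2(A_\rho)}\leq C\|\eta v\|^2+Cy^{-1}N,
$$
with constants independent of $\rho$ and $L$.

Now $v=e^{-yh}v_L$ and $d=e^{-yh}(d_L+ikh'\omega v_L)$, with $0\leq h\leq\frac12$. So the same inequality holds for $d_L$ and $v_L$. We use $|\nabla|v_L||\leq|d_L|$ in the second inequality of \eqref{eq:trace}, and take the supremum over $\rho$. This gives
$$
N^2\leq C\|\eta v_L\|^2+Cy^{-1}N.
$$
Finally, for any $R$,
$$
\|\eta v_L\|^2\leq N^2\int_R^\infty\eta^2\,dr+C_R\|u\|^2_{H^1}.
$$
Fix $R$ so large that the first term can be absorbed. The background estimate bounds the second by $Cy^{-2}$, and $N\leq C/y$ follows.
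\end{proof}

\section{Averaging in the energy}\label{sec:average}

The factor $y^{-1}$ in Proposition~\ref{prop:reflection} can be removed by integrating in the energy.

\begin{prop}\label{prop:average}
Let $J\subset(0,\infty)$ be a compact interval. There is $C$ such that for all $\ell\in\cY$ and $0<\delta\leq1$,
$$
\delta\int_J\|(H-k^2)^{-1}E_k\ell\|^2\,d\kappa\leq C\|\ell\|_\cY^2,\qquad k=(\kappa^2+i\delta)^{1/2}.
$$
\end{prop}

\begin{proof}
By density, \eqref{eq:background} and \eqref{eq:E}, we may assume that $\ell$ has compact support. Choose $0<\lambda_-<\lambda_+$ with $\lambda_-<\kappa^2<\lambda_+$ on $J$. Let $B$ be the closed upper half-disc with diameter $[\lambda_-,\lambda_+]$. For $\lambda$ near $B$ put
$$
k=(\lambda+i\delta)^{1/2},\quad k'=(\lambda-i\delta)^{1/2},\quad u=(H-k^2)^{-1}E_k\ell,\quad m(\lambda)=\overline{\ell(e^{-i\Phi_{k'}}u)}.
$$
As $\ell$ is antilinear and compactly supported, $m$ is holomorphic near $B$. For real $\lambda$ we have $k'=\bar k$, so
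\begin{equation}\label{eq:imm}
\im m(\lambda)=-\im\langle(H-k^2)u,u\rangle=\delta\|u\|^2.
\end{equation}

To bound $m$ on $B$, write $e^{-i\Phi_{k'}}u=\mu w$, where $w=e^{-i\Phi_k}u$ and
$$
\mu=e^{i(\Phi_k-\Phi_{k'})}=\exp\Big(-\frac{2\delta}{k+k'}\Big(r+\frac W{2kk'}\Big)\Big).
$$
Both $k$ and $k'$ stay in a fixed compact subset of the open right half-plane. By \eqref{eq:W}, for some $c>0$,
$$
|\mu|\leq Ce^{-c\delta r},\qquad|\nabla\mu|\leq C\delta(1+\eta)e^{-c\delta r}.
$$
The last function is bounded in $L^2(dr)$ uniformly in $\delta$, so $\|\mu w\|_\cX\leq C\|w\|_\cX$. Since $\im k\geq c\im\lambda$, Proposition~\ref{prop:reflection} gives
$$
|m(\lambda)|\leq C(\im\lambda)^{-1}\|\ell\|^2_\cY.
$$

Let $p(\lambda)=(\lambda-\lambda_-)(\lambda_+-\lambda)$. On the semicircle, $|p(\lambda)|=(\lambda_+-\lambda_-)\im\lambda$. Cauchy's theorem therefore yields
$$
\Big|\int_{\lambda_-}^{\lambda_+}p(\lambda)m(\lambda)\,d\lambda\Big|\leq C\|\ell\|_\cY^2.
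$$
Take the imaginary part and use \eqref{eq:imm}, noting that $p>0$ on $(\lambda_-,\lambda_+)$.
\end{proof}

\section{Wave operators}\label{sec:wave}

Fix $\sigma\in C^\infty(\Sph)$ and $a\in C_c^\infty(0,\infty)$, with $\supp a\subset J=[\kappa_-,\kappa_+]$ and $\kappa_->0$. Set
\begin{equation}\label{eq:f}
\hat f(\kappa\omega)=\sqrt{2\pi}\,i^{(n-1)/2}\kappa^{-(n-1)/2}a(\kappa)\sigma(\omega),\qquad b(x)=r^{-(n-1)/2}\sigma(\omega).
\end{equation}
Such $f$ span a dense subspace of $L^2$. We have $\|f\|^2=2\pi\|a\|_{L^2}^2\|\sigma\|_{L^2}^2$ and
\begin{equation}\label{eq:Uf}
\tilde U(t)f=\sqrt{\pi/it}\;e^{ir^2/4t-itW/r}a(r/2t)\,b.
\end{equation}
In this section and the next, $k=(\kappa^2+i\delta)^{1/2}$ with $\kappa\in J$ and $0\leq\delta\leq1$, and constants may depend on $f$. We use Plancherel's theorem in the form
\begin{equation}\label{eq:Plancherel}
\int_\RR\Big\|\int_Je^{-i\kappa^2t}\varphi(\kappa)\,d\kappa\Big\|^2dt=\pi\int_J\|\varphi(\kappa)\|^2\,\frac{d\kappa}\kappa.
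\end{equation}

By a \emph{cutoff} we mean a smooth function $\zeta(r,\kappa)$ with values in $[0,1]$, which is $0$ for $r\leq1$ and is $1$ for large $r$, uniformly in $\kappa\in J$. We write $\zeta'=\pa_r\zeta$. The transmitted wave is $e^{i\Phi_k}\zeta b$. To apply $H-k^2$ to it, note that \eqref{eq:eikonal} gives, for compactly supported $z\in H^1$,
\begin{align*}
\langle(H-k^2)e^{i\Phi_k}w,e^{i\Phi_{\bar k}}z\rangle=\int&\nabla w\cdot\nabla\bar z+i\Big(k\omega-\frac{\nabla W}{2k}\Big)\cdot(w\nabla\bar z-\bar z\nabla w)\\
&+\Big(V_s+\frac{|\nabla W|^2}{4k^2}\Big)w\bar z-Q\cdot\nabla(w\bar z).
\end{align*}
Take $w=\zeta b$. Since $2\pa_rb+(n-1)b/r=0$, the term containing $k\omega$ integrates by parts to $-2ik\int\zeta'b\bar z$. Collecting the remaining terms, we find
\begin{equation}\label{eq:quasi}
(H-k^2)(e^{i\Phi_k}\zeta b)=F_{\kappa,\delta}+E_k(\zeta\ell_k).
\end{equation}
Here $\zeta\ell_k$ denotes the pair $(\zeta G_k,\zeta g_k)$, and
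\begin{align*}
G_k&=\nabla b-\Big(\frac{i\nabla W}{2k}+Q\Big)b,\\
g_k&=\Big(\frac{i\nabla W}{2k}-Q\Big)\cdot\nabla b+\Big(V_s+\frac{|\nabla W|^2}{4k^2}\Big)b,\\
F_{\kappa,\delta}&=e^{i\Phi_k}\Big(-2ik\zeta'b-\dv(\zeta'b\,\omega)+\Big(\frac{i\pa_rW}{2k}-Q\cdot\omega\Big)\zeta'b\Big).
\end{align*}

The compactly supported term $F_{\kappa,\delta}$ launches the wave. It is smooth in $(\kappa,\delta)\in J\times[0,1]$ with values in $L^2$. So
$$
F_\delta(s)=\int e^{-i\kappa^2s}a(\kappa)F_{\kappa,\delta}\,d\kappa
$$
is continuous in $\delta$ and satisfies $\|F_\delta(s)\|\leq C_\zeta(1+s^2)^{-1}$. We define
$$
Z(\zeta)=i\int_\RR e^{isH}F_0(s)\,ds\in L^2.
$$

The last term of \eqref{eq:quasi} is the source of the reflected wave. For bounded $\chi(r,\kappa)$ vanishing for $r\leq1$, and $\delta>0$, we measure its effect by the seminorm
$$
\cE_\delta(\chi)=\Big(\delta\int_J\|(H-k^2)^{-1}E_k(\chi\ell_k)\|^2\,d\kappa\Big)^{1/2}.
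$$
Let $\eta_1=\eta+1/r\in L^2(1,\infty)$. The pair $\ell_k$ is a polynomial in $1/k$, and each of its coefficients $(G,g)$ satisfies $\|G\|_r\leq C\eta_1$ and $\|g\|_r\leq C\eta_1^2$. Applying Proposition~\ref{prop:average} to the coefficients, we get
\begin{equation}\label{eq:error}
\cE_\delta(\chi)\leq C\|\chi\eta_1\|_{L^2(1,\infty)}\qquad\text{if $\chi$ is independent of $\kappa$}.
\end{equation}

For bounded measurable $\varphi:(0,\infty)\to L^2$ let
$$
[\varphi]=\limsup_{\delta\to0}\Big(2\delta\int_0^\infty e^{-2\delta t}\|\varphi(t)\|^2\,dt\Big)^{1/2}.
$$
This seminorm is the $L^2$ norm on constants. It vanishes on functions tending to zero, and it is invariant under time translations.

\begin{lemma}\label{lemma:compare}
There is $C$ such that for every cutoff $\zeta$,
$$
[e^{itH}\tilde U(t)f-Z(\zeta)]\leq C\sup_{0<\delta\leq1}\cE_\delta(\zeta).
$$
\end{lemma}

\begin{proof}
Write $[\varphi]_\delta^2=2\delta\int_\RR\|\varphi(t)\|^2dt$, and let
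\begin{align*}
v_\delta(t)&=\int e^{-i\kappa^2t}a(\kappa)e^{i\Phi_k}\zeta b\,d\kappa,&v_\delta^0(t)&=1_{t>0}\,e^{-\delta t}\tilde U(t)f,\\
u_\delta(t)&=\int e^{-i\kappa^2t}a(\kappa)(H-k^2)^{-1}F_{\kappa,\delta}\,d\kappa,&u_\delta^0(t)&=1_{t>0}\,e^{-\delta t}e^{-itH}Z(\zeta).
\end{align*}
For $\delta>0$ we have $e^{i\Phi_k}\zeta b\in H^1$. So \eqref{eq:quasi} and \eqref{eq:Plancherel} give $[v_\delta-u_\delta]_\delta\leq C\cE_\delta(\zeta)$. It remains to show that $[u_\delta-u^0_\delta]_\delta$ and $[v_\delta-v_\delta^0]_\delta$ tend to zero with $\delta$.

Expressing the resolvent through the unitary group gives
$$
e^{itH}u_\delta(t)=i\int_\RR1_{t>s}\,e^{-\delta(t-s)}e^{isH}F_\delta(s)\,ds.
$$
By Minkowski's inequality,
$$
[u_\delta-u_\delta^0]_\delta\leq\int_\RR\big[1_{t>s}e^{-\delta(t-s)}F_\delta(s)-1_{t>0}e^{-\delta t}F_0(s)\big]_\delta\,ds,
$$
which tends to zero by dominated convergence.

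Next, $[v_\delta^0]_\delta=\|f\|$, while \eqref{eq:Plancherel} gives
$$
[v_\delta]_\delta^2=2\pi\delta\iiint\kappa^{-1}|a(\kappa)\sigma(\omega)|^2\zeta^2e^{-2(\im k)S_k}\,dr\,d\omega\,d\kappa.
$$
With $r=\rho/\delta$, the exponent $2(\im k)S_k$ tends to $\rho/\kappa$ and is at least $c\rho-C$. Hence $[v_\delta]_\delta\to\|f\|$.

Fix $M$, and consider the region $M^{-1}\leq\delta t\leq M$, $r/2t\in J$. There $\zeta=1$ for small $\delta$, and
$$
\Phi_k-\kappa r=\frac{i\delta r}{k+\kappa}-\frac W{2k}
$$
has $\kappa$-derivatives that are $O(1+|W|)=o(\sqrt t)$. So Lemma~\ref{lemma:Fresnel} applies to $A=ae^{i(\Phi_k-\kappa r)}$ with $\ep=o(1)$. Moreover,
$$
A(r/2t)=a(r/2t)e^{-\delta t-itW/r}+o(1).
$$
By \eqref{eq:Uf}, $v_\delta-v^0_\delta=o(\delta^{n/2})$ uniformly on the region. Its restriction to the region thus has $[\,\cdot\,]_\delta$ norm $o(1)$. Off the region, $v_\delta^0$ has norm $O(M^{-1/2})$. As $M$ is arbitrary, the inner product of $v_\delta-v_\delta^0$ with $v_\delta^0$ tends to zero. Together with the convergence of the norms, this proves $[v_\delta-v_\delta^0]_\delta\to0$.
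\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $\zeta_R$ be a cutoff that is independent of $\kappa$ and vanishes for $r\leq R$. By Lemma~\ref{lemma:compare} and \eqref{eq:error},
$$
[e^{itH}\tilde U(t)f-Z(\zeta_R)]\leq C\|\eta_1\|_{L^2(R,\infty)}.
$$
Thus $Z(\zeta_R)$ is Cauchy as $R\to\infty$. By Lemma~\ref{lemma:free} its limit $\Omega f$ satisfies
\begin{equation}\label{eq:Abel}
[e^{itH}U(t)f-\Omega f]=0.
\end{equation}
The operators $e^{itH}U(t)$ are unitary. So the set of $f$ for which \eqref{eq:Abel} holds with some vector $\Omega f$ is a closed subspace, on which $\Omega$ is a linear isometry. It contains the functions \eqref{eq:f}, and hence is all of $L^2$. Taking $\delta=1/T$ gives \eqref{eq:mean}. Translating $t$ by $s$ in \eqref{eq:Abel} and using Lemma~\ref{lemma:free} gives $\Omega=e^{isH}\Omega e^{is\Delta}$.

If $n=1$ and $V\in L^1+L^2$, then $H$ is a Sturm--Liouville operator with essential spectrum $[0,\infty)$ and spectral multiplicity at most two. In spectral representations of $-\Delta$ and of the absolutely continuous part of $H$, the intertwining isometry $\Omega$ acts fiberwise. At almost every positive energy it maps $\mathbb C^2$ isometrically into a space of dimension at most two, so it is onto.
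\end{proof}

We record that Lemma~\ref{lemma:compare} and \eqref{eq:Abel} imply, for every cutoff,
\begin{equation}\label{eq:OmegaZ}
\|\Omega f-Z(\zeta)\|\leq C\sup_{0<\delta\leq1}\cE_\delta(\zeta).
\end{equation}

\section{Strong convergence}\label{sec:strong}

We keep $f$ as in \eqref{eq:f}. To reach an individual time $T$, we launch each frequency $\kappa$ from the radius $2\kappa T$. The first step is to show that little happens over times slightly longer than $\sqrt T$.

\begin{lemma}\label{lemma:short}
There is $L=L(T)\leq T$, with $L/\sqrt T\to\infty$, such that
$$
\sup_{T\leq s\leq T+L}\|e^{isH}\tilde U(s)f-e^{iTH}\tilde U(T)f\|\to0\qquad\text{as}\ T\to\infty.
$$
\end{lemma}

\begin{proof}
Write $\tilde U(t)f=e^{ir^2/4t}\varphi$. On the support of $\varphi$, $r$ is comparable to $t$. By \eqref{eq:hyp} and \eqref{eq:W}, $\|\nabla\varphi\|+\|\eta\varphi\|=o(t^{-1/2})$. Since $(\pa_t+\frac rt\pa_r)(tW/r)=\pa_rW$, we have
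$$
(i\pa_t-H)\tilde U(t)f=e^{ir^2/4t}\big(\Delta\varphi-(V_s+\dv Q)\varphi\big).
$$
The $H^{-1}$ norm of the right side is at most $C(\|\nabla\varphi\|+\|\eta\varphi\|)=o(t^{-1/2})$. If $L/\sqrt T$ tends to infinity slowly enough, the difference in the statement thus tends to zero in $H^{-1}$. It is bounded in $H^1$, so it tends to zero in $L^2$.
\end{proof}

Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $T$ define the cutoff
$$
\zeta_T(r,\kappa)=\Theta\big((r/2\kappa-T)/L\big).
$$

\begin{lemma}\label{lemma:launch}
$Z(\zeta_T)-e^{iTH}\tilde U(T)f\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $P(s)=-iL^{-1}\Theta'((s-T)/L)\tilde U(s)f$. By Lemma~\ref{lemma:short} it suffices to show that $\int\|F_0(s)-P(s)\|\,ds\to0$. Let $\|\cdot\|_2$ denote the $L^2$ norm in $(s,x)$. Splitting at $|s-T|=M$, applying Cauchy--Schwarz and optimizing in $M$ gives
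$$
\Big(\int\|\varphi(s)\|\,ds\Big)^2\leq C\|\varphi\|_2\,\|(s-T)\varphi\|_2.
$$
So it is enough to prove
\begin{equation}\label{eq:two}
\|F_0-P\|_2=o(L^{-1/2}),\qquad\|(s-T)(F_0-P)\|_2=O(L^{1/2}).
\end{equation}

On the support of $F_{\kappa,0}$ we have $T\leq r/2\kappa\leq T+L$. Thus $r$ is comparable to $T$, and for fixed $r$ the variable $\kappa$ ranges over an interval of length $O(L/T)$. Moreover,
$$
F_{\kappa,0}=-iL^{-1}\Theta'\big((r/2\kappa-T)/L\big)e^{i\Phi_\kappa}b+O\big(L^{-1}(L^{-1}+\eta_1)r^{-(n-1)/2}\big).
$$
By \eqref{eq:Plancherel} the remainder contributes $o(L^{-1/2})$ to $\|F_0\|_2$. Let $P_1(s)$ be the contribution of the first term. Again by \eqref{eq:Plancherel},
$$
\|P_1\|_2^2=L^{-1}\|\Theta'\|_{L^2}^2\|f\|^2=\|P\|_2^2.
$$
Each $\kappa$-derivative of the amplitude $ae^{-iW/2\kappa}\Theta'((r/2\kappa-T)/L)$ costs a factor $O(1+|W|+T/L)=o(\sqrt T)$. Lemma~\ref{lemma:Fresnel} gives $P_1-P=o(L^{-1}T^{-n/2})$ on $\supp P$, a set of measure $O(LT^n)$. Hence
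$$
\|P_1-P\|_2^2=-2\re\langle P_1-P,P\rangle=o(L^{-1}),
$$
which proves the first part of \eqref{eq:two}.

On the support of $F_{\kappa,0}$ we also have $\pa_\kappa(\Phi_\kappa-\kappa^2T)=O(L)$, and $T/L=O(L)$. It follows that
$$
\pa_\kappa\big(\kappa^{-1}e^{-i\kappa^2T}aF_{\kappa,0}\big)=O\big((1+\eta_1)r^{-(n-1)/2}\big).
$$
An integration by parts in $\kappa$ and \eqref{eq:Plancherel} give $\|(s-T)F_0\|_2^2=O(L)$. The same bound for $P$ is immediate.
\end{proof}

It remains to estimate $\cE_\delta(\zeta_T)$. We use a dyadic decomposition of Rademacher--Menshov type.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Divide $J$ into $2^m$ equal intervals, and let $\kappa_m$ be the left endpoint of the one containing $\kappa$. Then
$$
\zeta_T(r,\kappa)=\zeta_T(r,\kappa_-)+\sum_{m\geq0}\chi_m(r,\kappa),\qquad\chi_m=\zeta_T(r,\kappa_{m+1})-\zeta_T(r,\kappa_m).
$$
Each $\chi_m$ is supported in $2\kappa_-T\leq r\leq4\kappa_+T$, and $|\chi_m|\leq C\min(1,2^{-m}T)$. In particular the series converges uniformly.

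On each interval $I$ of generation $m+1$, the function $\chi_m$ equals a function $\chi_I(r)$ independent of $\kappa$. The nonzero $\chi_I$ are increments of $\zeta_T(r,\cdot)$ over disjoint intervals. Since $\zeta_T$ is monotone in $\kappa$, we have $\sum_I|\chi_I|\leq1$. Thus \eqref{eq:error} gives
$$
\cE_\delta(\chi_m)^2\leq\sum_I\cE_\delta(\chi_I)^2\leq C\min(1,2^{-m}T)\int_{2\kappa_-T}^{4\kappa_+T}\eta_1^2\,dr.
$$
Summing the square roots, we obtain, uniformly in $\delta$,
$$
\cE_\delta(\zeta_T)\leq C\|\eta_1\|_{L^2(2\kappa_-T,\infty)}+C(\log T)\,\|\eta_1\|_{L^2(2\kappa_-T,\,4\kappa_+T)}.
$$
This tends to zero by hypothesis. By \eqref{eq:OmegaZ} and Lemmas~\ref{lemma:launch} and \ref{lemma:free}, $e^{iTH}U(T)f\to\Omega f$. Linearity and density complete the proof.
\end{proof}

\section{Failure of strong convergence}\label{sec:counter}

The potential $\cos(r^2/2T)$ resonates with the frequency $\kappa$ at $r=2\kappa T$. A dispersed wave therefore meets the resonance at the same time $T$ for every $\kappa$. We choose the amplitude so that the $L^2$ norm of the potential is small, while the second order phase shift accumulated on the approach to the resonance is of size one. Potentials whose frequency grows with position were used in \cite{MTT} to produce a logarithmic divergence in the stationary series, and we borrow this device.

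Let $T_j=e^{j^2}$ for $j\geq2$. Choose $\chi_j\in C_c^\infty$ supported in $[T_j/2j,2jT_j]$, equal to $1$ on $[T_j/j,jT_j]$, and monotone on either side of that interval. The supports are disjoint. Set
$$
V(r)=\sum_{j\geq2}\frac{2\chi_j(r)}{(r\log T_j)^{1/2}}\cos\frac{r^2}{2T_j}.
$$
Then $|V|\leq C(r\log r)^{-1/2}$ for $r\geq2$, and $\int V^2dr\leq C\sum j^{-2}\log j<\infty$. By an integration by parts, the integral of the $j$th term over any interval is $O(j^{3/2}T_j^{-1/2})$. So $W(r)=\int_0^rV$ has a finite limit $W_\infty$.

Let
$$
U_0(t)f=(2it)^{-n/2}e^{ir^2/4t}\hat f(x/2t),\qquad s_j=\tfrac34T_j,\qquad t_j=T_j-T_j^{7/8},
$$
and let $\Lambda$ be the unitary Fourier multiplier with symbol $\exp(-i/(64|\xi|^3))$.

\begin{prop}\label{prop:chirp}
For every $f\in L^2$,
$$
e^{it_jH}U_0(t_j)\Lambda f-e^{is_jH}U_0(s_j)f\to0\qquad\text{as}\ j\to\infty.
$$
\end{prop}

\begin{proof}
We may assume $\hat f\in C_c^\infty(\RR^n\setminus0)$. Write $T=T_j$, and work in the region $s_j\leq t\leq t_j$, $x/2t\in\supp\hat f$. There $r$ is comparable to $T$, and for large $j$,
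$$
V=\beta(e^{i\phi}+e^{-i\phi}),\qquad\beta=(r\log T)^{-1/2},\qquad\phi=r^2/2T.
$$
We look for an approximate solution
$$
u=(2it)^{-n/2}e^{ir^2/4t}\sum_{|m|\leq2}g_me^{im\phi},
$$
and put $g_m=0$ for $|m|>2$. With $\cD=\pa_t+\frac rt\pa_r$, a direct computation gives
$$
(i\pa_t-H)u=(2it)^{-n/2}e^{ir^2/4t}\sum_{|m|\leq3}e_me^{im\phi},
$$
where
\begin{gather*}
e_m=\cL_mg_m-d_mg_m-\beta(g_{m-1}+g_{m+1}),\\
\cL_m=i\cD+\Delta+\frac{im}T(2r\pa_r+n),\qquad d_m=\frac{mr^2(T+mt)}{tT^2}.
\end{gather*}
In our region $|d_{-1}|\geq cT^{-1/8}$, while $|d_1|,|d_{\pm2}|\geq c$. Define
\begin{gather*}
g_0=\hat f(x/2t)\,e^{-i(t/r)^3\tau(t)},\qquad\tau(t)=\frac1{\log T}\log\frac{t^2}{T^2-t^2},\\
g_{\pm1}=-\beta g_0/d_{\pm1},\qquad g_{\pm2}=-\beta g_{\pm1}/d_{\pm2}.
\end{gather*}
We have $\cD(x/t)=0$ and
$$
\beta^2\Big(\frac1{d_1}+\frac1{d_{-1}}\Big)=-\frac{2t^2T^2}{r^3(T^2-t^2)\log T}=-\Big(\frac tr\Big)^3\tau'(t).
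$$
Therefore
$$
e_0=\Delta g_0,\quad e_{\pm1}=\cL_{\pm1}g_{\pm1}-\beta g_{\pm2},\quad e_{\pm2}=\cL_{\pm2}g_{\pm2},\quad e_{\pm3}=-\beta g_{\pm2}.
$$

The function $\tau$ is bounded on $[s_j,t_j]$, uniformly in $j$, and
$$
g_0=O(1),\qquad g_{\pm1}=O(T^{-3/8}),\qquad g_{\pm2}=O(T^{-7/8}).
$$
Each $x$-derivative improves these bounds by a factor $T^{-1}$, and a $t$-derivative improves them by $T^{-7/8}$. Hence $e_m=O(T^{-5/4})$ for all $m$. These errors are supported in a set of volume $O(T^n)$, so
$$
\|e^{it_jH}u(t_j)-e^{is_jH}u(s_j)\|\leq\int_{s_j}^{t_j}\|(i\pa_t-H)u\|\,dt=O(T^{-1/4}).
$$
Finally, $\tau(s_j)\to0$ and $\tau(t_j)\to1/8$, while $(t/r)^3=1/(8|\xi|^3)$ for $\xi=x/2t$. Thus $u(s_j)=U_0(s_j)f+o(1)$ and $u(t_j)=U_0(t_j)\Lambda f+o(1)$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Suppose that $e^{itH}U(t)f$ converges, and let $\hat f_1=e^{-iW_\infty/(2|\xi|)}\hat f$. By dominated convergence, $U(t)f-e^{it\Delta}f_1\to0$. Lemma~\ref{lemma:free}, applied with $W=0$, then shows that $e^{itH}U_0(t)f_1$ converges. Proposition~\ref{prop:chirp} now gives
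$$
\|\Lambda f_1-f_1\|=\|e^{it_jH}U_0(t_j)(\Lambda f_1-f_1)\|\to0.
$$
The symbol of $\Lambda$ differs from $1$ almost everywhere, so $f_1=0$, and hence $f=0$.
\end{proof}

For $n=1$ the potential is even. Restriction to odd functions therefore gives the same counterexample on the half-line with the Dirichlet condition.

\begin{thebibliography}{99}

\bibitem{Agmon} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{BY} S.~Becker and M.~Yang, Lenses make many points: pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

\bibitem{CK} M.~Christ and A.~Kiselev, Scattering and wave operators for one-dimensional Schr\"odinger operators with slowly decaying nonsmooth potentials, \emph{Geom. Funct. Anal.} 12 (2002), 1174--1234.

\bibitem{CT} J.-M.~Combes and L.~Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973), 251--270.

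\bibitem{HUV} M.~de Hoop, G.~Uhlmann and A.~Vasy, Diffraction from conormal singularities, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 351--408.

\bibitem{DK} P.~Deift and R.~Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, \emph{Comm. Math. Phys.} 203 (1999), 341--347.

\bibitem{DenDirac} S.~Denisov, On the existence of wave operators for some Dirac operators with square summable potential, \emph{Geom. Funct. Anal.} 14 (2004), 529--534.

\bibitem{Den04} S.~Denisov, Absolutely continuous spectrum of multidimensional Schr\"odinger operator, \emph{Int. Math. Res. Not.} (2004), no.~74, 3963--3982.

\bibitem{Den19} S.~Denisov, Spatial asymptotics of Green's function for elliptic operators and applications: a.c.\ spectral type, wave operators for wave equation, \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{DenKis} S.~Denisov and A.~Kiselev, Spectral properties of Schr\"odinger operators with decaying potentials, \emph{Proc. Sympos. Pure Math.} 76, Part 2 (2007), 565--589; arXiv:math/0509668.

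\bibitem{DY} S.~Denisov and G.~Young, Wave operators for Jacobi matrices, preprint, 2025.

\bibitem{Dollard} J.~D.~Dollard, Asymptotic convergence and the Coulomb interaction, \emph{J. Math. Phys.} 5 (1964), 729--738.

\bibitem{Killip} R.~Killip, Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum, \emph{Int. Math. Res. Not.} (2002), no.~38, 2029--2061.

\bibitem{KLS} A.~Kiselev, Y.~Last and B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, \emph{Comm. Math. Phys.} 194 (1998), 1--45.

\bibitem{MTT} C.~Muscalu, T.~Tao and C.~Thiele, A counterexample to a multilinear endpoint question of Christ and Kiselev, \emph{Math. Res. Lett.} 10 (2003), 237--246.

\bibitem{Per} G.~Perelman, Stability of the absolutely continuous spectrum for multidimensional Schr\"odinger operators, \emph{Int. Math. Res. Not.} (2005), no.~37, 2289--2313.

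\bibitem{Saf} O.~Safronov, Absolutely continuous spectrum of a typical Schr\"odinger operator with a slowly decaying potential, arXiv:1111.5552.

\bibitem{Simon} B.~Simon, Schr\"odinger operators in the twenty-first century, in \emph{Mathematical Physics 2000}, Imperial College Press, 2000, 283--288.

\bibitem{Yafaev} D.~R.~Yafaev, Wave operators for the Schr\"odinger equation, \emph{Theoret. and Math. Phys.} 45 (1980), 992--998.

\end{thebibliography}

\end{document}
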